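\documentclass[10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathbf K}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}\newcommand{\fa}{\mathfrak a}
\newcommand{\half}{\tfrac12}\newcommand{\js}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Simultaneous non-vanishing of quadratic twists for arbitrarily many newforms with applications}
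\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any finite number of newforms of even weight and trivial character have infinitely many common quadratic twists with non-zero central $L$-values, whenever the root numbers permit. Nothing is assumed about levels, complex multiplication or residual representations. We attach to Kato's Euler system a $2$-adic measure on quadratic characters, prove that it is not a zero divisor, and minimise Selmer groups on its support. As applications, we obtain rank zero twists of non-simple modular abelian varieties, and we show that a single Shimura map is an isomorphism on Kohnen's plus space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f_1,\dots,f_r$ be holomorphic newforms of even weights, arbitrary levels and trivial character. We normalise $L$-functions to have centre $\half$ and write $\varepsilon(f)$ for the root number. The trivial character is counted as quadratic. Our only hypothesis is the following.
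\begin{itemize}
\item[(Sign)] There is a quadratic Dirichlet character $\chi_0$ with $\varepsilon(f_i\otimes\chi_0)=+1$ for all $i$.
\end{itemize}
Without it, every quadratic twist of $\prod_iL(f_i,s)$ vanishes at the centre.

For example, (Sign) holds whenever the $\varepsilon(f_i)$ are all equal. If they are $+1$, take $\chi_0=1$. If they are $-1$, take the character of an imaginary quadratic field in which all primes dividing the levels split. Our main result says that there is no other obstruction.

\begin{thmi}[Theorem \ref{main}]\label{A}
Assume {\rm(Sign)}, and let $S$ be a finite set of places of $\Q$. There are infinitely many quadratic characters $\chi$, equal to $\chi_0$ at the places in $S$, such that
\[L(f_1\otimes\chi,\half)\cdots L(f_r\otimes\chi,\half)\neq0.\]
\end{thmi}

\begin{rmk}
The proof uses an ultrafilter and a Ramsey theorem. It gives no lower bound for the number of such $\chi$ of bounded conductor.
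\end{rmk}

The theorem is assembled from three results. Let $f$ be a newform as above with $\varepsilon(f)=+1$, and let $S$ be sufficiently large. Denote by $\cX=\cX_S$ the group of quadratic characters that are trivial at every place of $S$. Let $V_f$ be the self-dual $2$-adic representation of $f$, and put $h_f(\chi)=\dim H^1(\Q,V_f\otimes\chi)\ge1$. By a \emph{measure} we mean the Fourier transform $\cX\to\cO$ of an integral $2$-adic measure on the dual of $\cX$.

\begin{thmi}[Theorem \ref{zeta}]\label{B}
There is a measure $z_f$ such that, for $1\ne\chi\in\cX$,
\[L(f\otimes\chi,\half)\ne0\quad\Longleftrightarrow\quad z_f(\chi)\ne0\ \text{ and }\ h_f(\chi)=1.\]
\end{thmi}

The second condition can be arranged for all the forms at once without losing the first.

\begin{thmi}[Theorem \ref{selmer}]\label{C}
Let $z$ be a measure that is non-zero at some non-trivial character. Then there is $1\neq\chi\in\cX$ with $z(\chi)\ne0$ and $h_{f_i}(\chi)=1$ for all $i$.
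\end{thmi}

We want to take $z=\prod z_{f_i}$, but the ring of measures has many zero divisors. Lemma \ref{zerodiv} shows that each of them vanishes on a coset of a subgroup of finite index. The last ingredient rules this out for $z_f$. The subgroups in question need not be defined by congruences.

\begin{thmi}[Theorem \ref{dense}]\label{D}
Every coset of every finite index subgroup of $\cX$ contains a character $\chi$ with $L(f\otimes\chi,\half)\ne0$.
\end{thmi}

\subsection{Relation to previous works}
For $r=1$, Theorem \ref{A} is due to Waldspurger \cite{Wa}; see also Friedberg--Hoffstein \cite{FH}. The case of two forms was raised by Hoffstein--Kontorovich \cite[\S1.4]{HK} and conjectured by Anandavardhanan--Prasad \cite[Conj.~1.3]{AP}. Munshi \cite{Mu} showed, for two forms of level one, that one good twist yields infinitely many. For elliptic curves over $\Q$ the statement follows from Goldfeld's conjecture, as observed by Diaconu \cite{Di}. A proof of that conjecture, building on Smith \cite{Sm,Sm2}, has been announced by OpenAI \cite{OA}, and Burungale--Tian \cite{BT} prove its even half for curves with abelian $2$-division field. These results concern weight two and rational coefficients, and we do not use them.

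Simultaneous non-vanishing was studied through measures on tame characters by Kriz--Nordentoft \cite{KN}, using primes at which the Euler factors are units. Dividing Kato's class by a determinant over a family of quadratic twists is the idea of \cite{OA,BT}. Theorem \ref{B} extends the integrality in \cite[Thm.~C]{BT} to all newforms. We dispense with the vanishing of a $\mu$-invariant by adding auxiliary primes in the manner of Taylor--Wiles.

The proof of Theorem \ref{C} follows Smith \cite{Sm} in comparing Cassels--Tate pairings over a cube of twists and detecting the result by iterated commutators. We need a diagonal value of a symmetric pairing, which the usual commutator does not see. In a related problem over function fields, Koymans--Pagano--Shusterman \cite{KPS} overcome this with quartic symbols, and Shen \cite{Sh} avoids it with two independent classes. Here we thicken one face of the cube and use the symmetry of the pairing. Choosing each prime to copy the Frobenius of the previous one is a device from the theory of embedding problems \cite[Ch.~IX]{NSW}.

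Theorem \ref{D} rests on Heath-Brown's large sieve and on the cancellation of main terms in its proof \cite{HB}. The decisive logarithm comes from the small average size of Hecke eigenvalues, as in Elliott--Moreno--Shahidi \cite{EMS}.

\section{Preliminaries}

\subsection{Galois representations attached to newforms}\label{galois}
Let $E/\Q_2$ be a sufficiently large finite extension, with integers $\cO$, uniformiser $\varpi$ and residue field $\F$. The set $S$ always contains $2$, $\infty$ and the primes dividing the levels. For a finite set $\Sigma\supset S$, let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$, and let $G_v$ be a decomposition group. We often use that a locally trivial class in $H^2(G_\Sigma,\mu_{2^n})$ is zero.

The representation $V=V_f$ is absolutely irreducible and carries an alternating pairing $\langle\,,\rangle$ to $E(1)$. Local--global compatibility gives $H^0(\Q_\ell,V)=0$ for every prime $\ell$. Hence $H^*(\Q_\ell,V)=0$ for odd $\ell$, and $H^1(\Q_2,V)$ is a quadratic plane with two isotropic lines, one of which is $H^1_f$. The space $H^1(G_\Sigma,V)$ does not depend on $\Sigma$ and has dimension $1+\dim H^2(G_\Sigma,V)$. By Poitou--Tate duality, its image in $H^1(\Q_2,V)$ is an isotropic line. All of this also applies to the quadratic twists of $V$.

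\subsection{Kato's zeta elements}
Let $\Lambda=\cO[[t]]$ be the Iwasawa algebra of the cyclotomic $\Z_2$-extension. Let $Q$ be a finite set of primes outside $S$, and $F$ a finite real abelian $2$-extension of $\Q$ unramified outside $Q$. For a stable lattice $T\subset V$ put $T_F=T\otimes\Lambda[\Gal(F/\Q)]$, with the inverse tautological action on the second factor. The characteristic polynomial $e$ of $H^2(\Q_2,T\otimes\Lambda)$ satisfies $e(0)\neq0$ by \S\ref{galois}.

\begin{thm}[Kato \cite{Ka}]\label{kato}
After enlarging $S$, there are a lattice $T$, an element $m\in\Frac(\Lambda)^\times$ and classes $\kappa_{F,Q}\in H^1(G_{S\cup Q},T_F)$ with the following properties.
\begin{enumerate}
\item The classes are compatible with shrinking $F$. Adding a prime $q$ to $Q$ multiplies the class by $P_q=\det(1-q^{-1}\mathrm{Fr}_q\mid T_F)$.
\item Let $\chi\in\cX$ factor through $F$, and put $\mathbf H^i=H^i(G_{S\cup Q},T\otimes\chi\otimes\Lambda)[\half]$. Then $\mathbf H^2$ is torsion, $\mathbf H^1$ is free of rank one and contains $\boldsymbol\kappa=m^{-1}\chi(\kappa_{F,Q})\neq0$, and $\mathrm{char}(\mathbf H^2)$ divides $e\cdot\mathrm{char}(\mathbf H^1/\boldsymbol\kappa)$.
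\item The value $\kappa(\chi)$ of $\boldsymbol\kappa$ at $t=0$ lies outside $H^1_f$ at $2$ if and only if $L(f\otimes\chi,\half)\ne0$. In that case $h_f(\chi)=1$.
\item Suppose that $\chi\ne1$ and $L(f\otimes\chi,\half)=0$. There are a non-zero scalar, with product $x$ by $\kappa(\chi)$, a finite set $\Sigma$ and a constant $C$ as follows. Let $\ell\notin\Sigma$ be a prime $\equiv1\pmod{2^{n+1}}$. Let $\Delta$ be the Galois group of the subfield of $\Q(\mu_\ell)$ of degree $2^n$, and suppose that $2$ splits in this field. Then $P_\ell x$ lifts to
\[c_\ell\in H^1(G_{\Sigma\cup\{\ell\}},T\otimes\chi\otimes\cO[\Delta]),\]
and the Tate pairing at $2$ of $c_\ell$ with a fixed generator of $H^1_f$ lies in $2^{-C}\Theta_\ell\,\cO[\Delta]$. Here $\Theta_\ell\in\cO[\Delta]$ is the central Mazur--Tate element of $f\otimes\chi$.
\end{enumerate}
\end{thm}

\begin{proof}
Take the classes (8.1.3) of \cite{Ka} for one choice of auxiliary data $c,d,\xi$ with non-zero modular symbol, and put the primes involved into $S$. Part (1) is Proposition 8.12 there. By Theorems 6.6 and 9.7, as in \S\S13.9--13.11, the $\chi$-component is a non-zero constant times the zeta element of $f\otimes\chi$, times the Euler factors at the odd primes of $S\cup Q$, times a factor $m$. This factor does not depend on $\chi$, because $\chi$ is trivial at $S$. Parts (2) and (3) are then Theorems 12.4, 12.5 and 14.5; for CM forms see also \cite{BT0}. Part (4) is Theorems 6.6 and 9.7 with $\chi(c)=\chi(d)=-1$, which makes the smoothing factors non-zero at the centre. The Gauss sums that occur form a unit of $\cO[\Delta]$.
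\end{proof}

\subsection{Measures on quadratic characters}
Call a subset of $\cX$ \emph{dense} if it meets every coset of every subgroup of finite index. The \emph{support} of a measure $z$ is $\{\chi:z(\chi)\ne0\}$. The pointwise product of two measures is a measure.

\begin{lem}\label{zerodiv}
If $z$ has dense support and $w$ is non-zero somewhere on a coset of a finite index subgroup, then so is $zw$. In particular, a product of measures with dense support has dense support.
\end{lem}

\begin{proof}
After translating and restricting, we may assume that the coset is the whole group and that $w(1)\ne0$. Choose an ultrafilter containing the support of $z$ and all subgroups of finite index. Define an operator on measures by $(Uy)(\chi)=\lim_\psi y(\chi\psi)$. It respects products.

Suppose that $y$ is the transform of $\mu$. Then $Uy$ is the transform of the measure giving a clopen set $W$ the mass
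\[\mu(W)-2\lim_\psi\mu(W\cap\{\psi=-1\}).\]
The map $\psi\mapsto\mu(W\cap\{\psi=-1\})$ is a homomorphism to the finite group $\cO/2$, so its limit there is zero. Thus $U\equiv1\pmod4$. It follows that
\[j\longmapsto(U^jy)(\chi)=\sum_a\binom ja((U-1)^ay)(\chi)\]
is a convergent power series on $\Z_2$. It is therefore zero or has finitely many zeros.

Hence $(U^jw)(1)\ne0$ for some $j\ge1$. So some $\psi$ in the support of $z$ has $(U^{j-1}w)(\psi)\neq0$. For all large $i$, both $(U^iz)(\psi)$ and $(U^iw)(\psi)$ are then non-zero, and $zw\ne0$.
\end{proof}

\subsection{Commutators and auxiliary primes}
Let $A$ be a finite ring killed by $2^n$. Let $x,y$ be cocycles of $G_\Sigma$ in two finite $A$-modules paired into $A(1)$, and suppose that $x\cup y=d\Phi$. If $a,b$ act trivially on both modules and on $\mu_{2^n}$, then $x$ and $y$ vanish on $[a,b]=aba^{-1}b^{-1}$, and
\begin{equation}\label{comm}
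\pm\Phi([a,b])=\langle x(a),y(b)\rangle-\langle x(b),y(a)\rangle .
\end{equation}

\begin{lem}\label{aux}
Suppose also that $g,a,b$ fix $\mu_{2^{n+1}}$ and that $x(g)=y(g)=0$. Let $\ell,\ell'$ be distinct primes whose Frobenius elements agree with $g[a,b]$ and $g$ on a sufficiently large finite quotient of $G_\Sigma$. There are characters $\eta_\ell,\eta_{\ell'}$ onto $\Z/2^n$, of conductors $\ell,\ell'$, such that $\eta=\eta_\ell-\eta_{\ell'}$ vanishes on $G_v$ for $v\in\Sigma$, and
\[(\inv_\ell+\inv_{\ell'})(\eta\cup\Phi)=\pm\Phi([a,b]).\]
\end{lem}

\begin{proof}
Fix a generator of $\mu_{2^n}$, and use the power residue symbols at the chosen places above $\ell$ and $\ell'$. They are even. Their values at a prime $p\in\Sigma$ are given by the action of Frobenius on $p^{1/2^n}$, which $[a,b]$ fixes. At $\ell$ and $\ell'$ the cocycles vanish, so $\Phi$ is an unramified homomorphism there. Up to a common sign, the two invariants are $\Phi(g[a,b])$ and $-\Phi(g)$.
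\end{proof}

\section{The construction}

\subsection{Integrality}
Fix $Q$. Let $F$ be the field cut out by the characters in $\cX$ unramified outside $Q$, and put $G=\Gal(F/\Q)$. Let $c$ be complex conjugation and $T^-=T^{c=-1}$. Let $C$ be the Selmer complex of $T_F$ over $G_{S\cup Q}$, with no condition at the finite places and with the condition
\[[\,T\xrightarrow{c-1}T^-]\otimes\Lambda[G]\qquad(\text{degrees }0,1)\]
at infinity. Restriction to $G_\infty$ is surjective on $H^2$ and bijective in higher degrees, so $C$ is perfect of amplitude $[0,2]$. It computes Galois cohomology in degree one, and in all degrees after inverting $2$. By Theorem \ref{kato}(2), $\det^{-1}C$ is a free $\Lambda[G]$-submodule of rank one in $H^1\otimes_\Lambda\Frac\Lambda$. Choose a generator $b_Q$ and write $\kappa_{F,Q}=Z_Qb_Q$.

Let $\cE$ be the completion of $\Lambda_{(\varpi)}$. Its residue field is $\K=\F((t))$.

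\begin{prop}\label{integral}
We have $Z_Q\in\cE[G]$.
\end{prop}

\begin{proof}
Put $W=T/\varpi$ and $W_\K=W\otimes\K$. The complex $C\otimes\K$ has no $H^0$. If its $H^2$ has dimension $h$, then its $H^1$ is a subspace of $H^1(G_{S\cup Q},W_\K)$ with a basis $x_0,\dots,x_h$. By Poitou--Tate duality, the dual of its $H^2$ has a basis $y_1,\dots,y_h$ of classes in $H^1(G_{S\cup Q},W_\K^*(1))$. These vanish at the finite places and are orthogonal to the $x_i$ at infinity.

Thus $C\otimes\cE[G]$ is represented by an $h\times(h+1)$ matrix, and $b_Q$ is a unit times its vector of maximal minors. If $h=0$, we are done. This is the case when $W$ is reducible. Indeed, its constituents are then characters of a real abelian field $F'$, and the Ferrero--Washington theorem \cite{FW} for $F'(i)$ leaves no non-zero class $y$.

Assume now that $W$ is absolutely irreducible. Its image is not a $2$-group. So some $g$ of pro-odd order has no eigenvalue $1$ on $W$, and this $g$ fixes $\mu_{2^\infty}$. Represent the $x_i$ and $y_j$ by cocycles over $\F[[t]]$ vanishing at $g$. After scaling, all the $x_i\cup y_j$ are locally trivial, hence are coboundaries $d\Phi_{ij}$.

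Let $G_0$ be the kernel of the action on $W$ and $\mu_{2^\infty}$. Restriction to $G_0$ is injective on both spaces $H^1$, because a central element of the quotient acts by a scalar different from $1$. The modules $W_\K$ and $W^*_\K(1)$ are absolutely irreducible and not isomorphic. Hence the values of $(x_i,y_j)$ on $G_0$ span $W_\K^{h+1}\oplus W_\K^*(1)^h$. It follows that the matrices
\[\bigl(\langle x_i(a),y_j(b)\rangle-\langle x_i(b),y_j(a)\rangle\bigr)_{j,i}\qquad(a,b\in G_0)\]
span all $h\times(h+1)$ matrices over $\K$. Choose $\nu=h(h+1)$ pairs $(a,b)$ that give a basis.

Fix $n$. Apply Lemma \ref{aux} to each pair, modulo a high power of $t$ and with distinct primes. This gives characters $\eta_1,\dots,\eta_\nu$ onto $\Z/2^n$. The Euler factors at the new primes are units, by the choice of $g$, so adding these primes does not change $C$. Adjoining the fields of the $\eta_u$ deforms our matrix to a matrix $\mathbf M$ over
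\[\cE[G][[s_1,\dots,s_\nu]]/\bigl((1+s_u)^{2^n}-1\bigr).\]
The coefficient of $s_u$ in $\mathbf M$, reduced to $\K$, is cup product with $\eta_u$, up to sign. Since $\eta_u$ vanishes at $S\cup Q$, the Poitou--Tate pairing of $\eta_u\cup x_i$ with $y_j$ is the sum in Lemma \ref{aux}, to the chosen precision. By \eqref{comm}, these $\nu$ coefficients are linearly independent.

Lift $\mathbf M$ to $\cE[G][[s]]$, and let $\mathfrak n$ be the maximal ideal of this ring. The entries of the lift are a system of power series coordinates, so it is the generic matrix. By the Hilbert--Burch theorem, its kernel is generated by its vector of maximal minors. Kato's class for the enlarged field is killed by $\mathbf M$ modulo $\mathfrak n^n$. By the Artin--Rees lemma, it is a multiple of that vector modulo $\mathfrak n^{n-n_0}$. Here $n_0$ is independent of $n$, because the generic matrix is. Setting $s=0$ and using Theorem \ref{kato}(1), we see that $\kappa_{F,Q}$ is arbitrarily close to the closed submodule $\cE[G]b_Q$.
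\end{proof}

\subsection{The root number}

\begin{prop}\label{parity}
Suppose that $\varepsilon(f)=+1$, $1\neq\chi\in\cX$ and $\kappa(\chi)\ne0$. Then $L(f\otimes\chi,\half)\ne0$.
\end{prop}

\begin{proof}
Suppose not, and take $x$ as in Theorem \ref{kato}(4). It lies in $H^1_f$ at $2$. An inertia element $g$ at a prime ramified in $\chi$ acts on $V\otimes\chi$ by $-1$, and we normalise $x(g)=0$. Let $G_0$ be the kernel of the action on $V\otimes\chi$ and $\mu_{2^\infty}$. As $g$ is central modulo $G_0$, the restriction of $x$ to $G_0$ is non-zero, so its values span $V$. Fix $a,b\in G_0$ with $\langle x(a),x(b)\rangle\ne0$.

The product $x\cup x$ is locally trivial, so $x\cup x=d\Phi$ modulo $2^n$. Take $\ell,\ell'$ as in Lemma \ref{aux}. Both Euler factors are $4$ modulo $2^n$, and both $\eta_\ell$ and $\eta_{\ell'}$ are trivial at $2$. Push $c_\ell$ and $c_{\ell'}$ to $(\cO/2^n)[\delta]/(\delta^2)$ along these characters, and subtract the coefficients of $\delta$. We get a cochain $x'$ with $dx'=\pm\eta\cup4x$.

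The element $\Theta_\ell$ has augmentation zero. Since $\varepsilon(f\otimes\chi)=+1$, inversion on $\Delta$ multiplies it by an element of $\Delta$ \cite[Ch.~I, \S17]{MTT}. So its coefficient of $\delta$ is killed by $2$, and likewise for $\ell'$. Hence $\inv_2(x'\cup x)$ is killed by a power of $2$ independent of $n$. The same holds at the other places of $\Sigma$, where $x$ is torsion.

Apply the reciprocity law to the cocycle $x'\cup x\pm4\eta\cup\Phi$. By Lemma \ref{aux} and \eqref{comm}, $8\langle x(a),x(b)\rangle$ is divisible by $2^{n-O(1)}$ for every $n$. This is a contradiction.
\end{proof}

\subsection{The zeta measure}

\begin{thm}\label{zeta}
Suppose that $\varepsilon(f)=+1$ and that $S$ is sufficiently large. There is a measure $z_f$ such that $L(f\otimes\chi,\half)\neq0$ implies $z_f(\chi)\ne0$ and $h_f(\chi)=1$. The converse holds for $\chi\ne1$.
\end{thm}

\begin{proof}
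Scale $m$ by a power of $\varpi$ so that $e/m$ is a unit of $\cE$. By Theorem \ref{kato}(2) and Proposition \ref{integral},
\[(e/m)Z_Q\in\Lambda[G][\half]\cap\cE[G]=\Lambda[G].\]
Adding a prime $q$ to $Q$ multiplies both the zeta class and the determinant by $P_q$. So we may choose the $b_Q$ along a cofinal sequence so that these elements are compatible. Their values at $t=0$ define $z_f$.

If $h_f(\chi)=1$, then $H^2(G_{S\cup Q},V\otimes\chi)=0$, so $\chi(b_Q)$ specialises to a basis of $H^1$. In that case $z_f(\chi)\ne0$ exactly when $\kappa(\chi)\neq0$. Now apply Theorem \ref{kato}(3) and Proposition \ref{parity}.
\end{proof}

\section{Selmer groups}

\subsection{Statement and set-up}

\begin{thm}\label{selmer}
Let $z$ be a measure, and suppose that $\mathcal Y=\{\chi\ne1:z(\chi)\ne0\}$ is non-empty. If $\chi\in\mathcal Y$ minimises $\sum_ih_{f_i}(\chi)$, then $h_{f_i}(\chi)=1$ for all $i$.
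\end{thm}

The proof occupies this section. Choose lattices $T_i\subset V_{f_i}\otimes\chi$, and suppose that $V=V_{f_1}\otimes\chi$ has $\dim H^1(\Q,V)\ge2$. Let $\Sigma$ consist of $S$ and the primes ramified in $\chi$. At one of the latter choose an inertia element $\sigma_0$ acting by $-1$ on all the $T_i$.

Choose cocycles $\xi',\xi''$ in $V$ with independent classes, both vanishing at $\sigma_0$, and with $\xi'$ non-trivial at $2$. The $\cO$-span $X$ of the values of $\xi=(\xi',\xi'')$ is a stable lattice in $V^2$, by absolute irreducibility. Scale the \emph{symmetric} form
\[B\bigl((a,b),(a',b')\bigr)=\langle a,b'\rangle+\langle a',b\rangle\]
so that $B(X,X)=\cO(1)$. Fix $g,g'\in G_\Q$ such that
\begin{equation}\label{unit}
B(\xi(g),\xi(g'))\ \text{ generates }\ \cO(1).
\end{equation}

Let $L$ be the field cut out by $\mu_4$, $X/2$, the $T_i/2$ and $\xi\bmod2$. Put $\Gamma=\Gal(L/\Q)$, and note that $\sigma_0\in G_L$. Let $\cG_0$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $L$ unramified outside $\Sigma$. Write it as a quotient of a free profinite group $\mathcal F_0$ on generators $g_1,\dots,g_d$.

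For a simple $\F_2[\Gamma]$-module $M$, the group $H^2(\cG_0,M)$ is finite. So we can choose finitely many $r_a\in\ker(\mathcal F_0\to\cG_0)$ such that no non-zero equivariant homomorphism from this kernel to such an $M$ kills them all. For $Y\in\{X,T_1,\dots,T_r\}$, a cocycle $\mathcal F_0\to Y$ is given by its vector of values $v\in Y^d$. It descends to $\cG_0$ if and only if its vector $\mathbf A_Yv$ of values on the $r_a$ is zero. Fix $\rho$ such that all non-zero elementary divisors of the $\mathbf A_Y$ divide $2^\rho$.

Take $K\ge2\rho+9$ sufficiently large, in particular with $2^K\nmid z(\chi)$. Put $N=3K$. Take $m\ge N$ such that
\begin{equation}\label{binom}
\binom{2^m}a\equiv0\pmod{2^N}\qquad\text{for }0<a\le(2N+3)(N+2).
\end{equation}

\subsection{The twisting primes}
Let $\mathcal H$ be a $K$-uniform hypergraph on an ordered vertex set $\{1,2,\dots\}$, finite and to be specified in \S\ref{cube}. To each vertex $j$ we attach a prime $q_j$, an inertia element $\sigma_j$ generating tame inertia, and a Frobenius lift $\varphi_j$ in the same decomposition group.

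Let $E_j$ be the compositum of all number fields of degree at most $b$ unramified outside $\Sigma\cup\{q_1,\dots,q_j\}$. It is finite over $\Q$. The bound $b$ is large in terms of the data fixed so far. In particular, $E_0$ contains the ray class field of $L$ modulo $8$ and the fields of $\mu_{2^{N+1}}$, of each $Y/2^{N+1}$, and of $\xi\bmod2^{N+1}$.

For an edge $J=\{j_1<\dots<j_K\}$ put
\[a_J=[\sigma_{j_1},[\sigma_{j_3},[\sigma_{j_4},\dots,[\sigma_{j_{K-1}},g]\dots]]],\qquad b_J=[\sigma_{j_2},g'],\qquad\gamma_J=[a_J,b_J].\]
The element $\gamma_J$ is trivial on abelian extensions of $L$. It is also trivial on any Galois extension of $\Q$ unramified at one of $q_{j_1},\dots,q_{j_{K-1}}$. Let $\gamma_j$ be the product of the $\gamma_J$ with $\max J=j$. Starting from $\tau_1=\sigma_0$, use Chebotarev's theorem to choose $q_j$ with
\[\varphi_j=\tau_j\gamma_j\ \text{ on }E_{j-1},\qquad\text{and put}\qquad\tau_{j+1}=\varphi_j\gamma_j^{-1}.\]
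Here we take the lift $\varphi_j$ that fixes $\sqrt{q_j}$. Then $\varphi_j=\sigma_0$ on $E_0$, and $\tau_j=\tau_{l+1}$ on $E_l$ for all $j>l$.

The chosen prime $\mathfrak q_j$ of $L$ is completely split over $\Q$ and has a generator $\pi_j\equiv1\pmod8$. By Shapiro's lemma, the character $\chi_{\pi_j}\colon G_L\to\F_2$ gives a cocycle $u_j\colon G_\Q\to\F_2[\Gamma]$ with
\[u_j(h)=\sum_{\gamma\in\Gamma}\chi_{\pi_j}(\gamma^{-1}h\gamma)\gamma\qquad(h\in G_L).\]
We have $u_j(\sigma_j)=1$, and $u_j(\sigma_l)=0$ for $l\neq j$. The augmentation of $u_j$ is the character of $\Q(\sqrt{q_j})$, which belongs to $\cX$.

Let $*$ denote inversion on $\F_2[\Gamma]$. Quadratic reciprocity in $L$ gives $u_j(\varphi_l)=u_l(\varphi_j)^*$, also when $j=l$. Put $s_l=u_l(\varphi_l)$, an element of augmentation zero. Our choice of $\tau_j$ gives
\begin{equation}\label{links}
u_l(\varphi_j)=u_j(\varphi_l)=s_l\qquad(l\le j).
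\end{equation}
Finally, let $\eta_j\colon G_\Q\to\Z/2^N$ be the character of conductor $q_j$ with $\eta_j(\sigma_j)=1$.

\subsection{Generators and relations}
Define $\cG$ as we defined $\cG_0$, but allow ramification at all the $q_j$. Lift the $g_i$ to $\cG$ so that all $u_j(g_i)$ and $\eta_j(g_i)$ vanish. This is achieved by multiplying by conjugates of the $\sigma_j$, and then by even powers of them. The $g_i$ and $\sigma_j$ generate $\cG$, as one sees on the Frattini quotient of $\ker(\cG\to\Gamma)$.

Let $\mathcal F$ be the free profinite group on these generators, and $\mathcal R=\ker(\mathcal F\to\cG)$. Lift the $\varphi_j$ to $\mathcal F$. Lift the $r_a$ to $\mathcal R$ along the map $\mathcal F\to\mathcal F_0$ that kills the $\sigma_j$. Put $r_j'=\varphi_j\sigma_j\varphi_j^{-1}\sigma_j^{-q_j}\in\mathcal R$.

\begin{lem}\label{complete}
A cocycle from $\mathcal F$ to a finite $2$-primary $\cG$-module descends to $\cG$ if it kills all the $r_a$ and $r_j'$.
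\end{lem}

\begin{proof}
It is enough to show that an equivariant homomorphism $\theta\colon\mathcal R\to M$ killing these elements is zero when $M$ is simple. Its transgression in $H^2(\cG,M)$ is trivial at each $q_j$, because $\theta(r'_j)=0$. By the Gysin sequence and \cite[(10.4.8)]{NSW}, it is inflated from $\cG_0$. So $\theta$ is the sum of a homomorphism pulled back from $\ker(\mathcal F_0\to\cG_0)$ and the restriction of a cocycle $c$ on $\mathcal F$. Subtracting $\sum_ju_j\cdot c(\sigma_j)$, which vanishes on $\mathcal R$, we may assume that $c$ factors through $\mathcal F_0$. Then $\theta$ itself is a pull-back, and the choice of the $r_a$ gives $\theta=0$.
\end{proof}

Fix, independently of $\mathcal H$, finitely many topological generators of each $G_v$ with $v\in\Sigma$. Let $\mathcal W\subset\mathcal F$ consist of the $r_a$ and of lifts of these generators.

\subsection{A cube of twists}\label{cube}
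Let $\mathcal F$ act on $Y[[t_1,t_2,\dots]]$, with $g_i$ acting through $Y$ and $\sigma_j$ acting by $1+t_j$. The value of a cocycle at $h$ is
\[c(h)=\sum_i\frac{\partial h}{\partial g_i}c(g_i)+\sum_l\frac{\partial h}{\partial\sigma_l}c(\sigma_l),\]
where the Fox derivatives lie in $\mathrm{End}(Y)[[t_1,t_2,\dots]]$. Consider their coefficients modulo $2^N$ in degrees at most $N$, for $h\in\mathcal W$ or $h=\varphi_j$. The \emph{support} of such a coefficient consists of the indices of the variables in its monomial, together with $j$ if $h=\varphi_j$ and $l$ if we differentiate by $\sigma_l$.

Call a set of vertices \emph{independent} if it contains no edge. Colour each independent set $I$ of size at most $N+2$ by the following data, indexed by means of the order on $I$:
\begin{itemize}
\item all the above coefficients with support $I$;
\item the elements $s_j$, $\eta_j(\varphi_l)$ and $\eta_j(h)$, for $j,l\in I$ and $h\in\mathcal W$;
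\item the coefficient of $\prod_{j\in I}t_j$, modulo $2^N$, in the multilinear polynomial over $\cO$ whose values at $t_j\in\{0,-2\}$ are the values of $z$ at the corresponding twists of $\chi$.
\end{itemize}
The number of colours does not depend on $\mathcal H$.

Finite ordered $K$-uniform hypergraphs form a Ramsey class \cite{NR}. This means that, given such a hypergraph $\mathcal H_0$ and a number of colours, $\mathcal H$ can be chosen as follows. For every colouring as above, it has an induced ordered copy of $\mathcal H_0$ on which the colour of an independent set depends only on its size.

Let $\mathcal H_0$ consist of consecutive intervals $I_1<\dots<I_K$, each of size $2^m$. Give it a single edge $J_0$, meeting every interval, and let $j_*=\max J_0$. Choose $\mathcal H$ for this $\mathcal H_0$, and fix a homogeneous copy. On this copy all the $s_j$ are equal to one element $s$. The character $\sum_{j\in I_i}\eta_j$ vanishes on $G_v$ for $v\in\Sigma$, and at the primes of the other intervals.

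A \emph{point} is a tuple $p=(x_1,\dots,x_K)$ with $x_i\in\{0,-2\}$, where we also allow $x_1=\delta\in\cO[\delta]/(\delta^2)$. At $p$ we substitute $t_j=x_i$ for $j\in I_i$, and $t_j=0$ outside the copy. Call $j$ \emph{active} if $t_j=-2$. A point with $x_1\ne\delta$ is a quadratic character $\psi\in\cX$. By \eqref{links}, $\psi(\varphi_j)=1$ for all $j$.

\begin{lem}\label{homog}
For a point $p$ and $v\in Y^d$, there is a unique cocycle $c_{p,v}$ on $\mathcal F$ with
\[c(g_i)=v_i,\qquad c(\sigma_j)=c(\varphi_j)\ \ (j\text{ active}),\qquad c(\sigma_j)=0\ \ (j\text{ inactive}).\]
Modulo $2^{K-3}$, its value at $h\in\mathcal W$ is independent of $p$, and its value at $\varphi_j$ for $j\in I_i$ depends only on $x_i$. Among points with $x_K=0$ the same holds modulo $2^N$, except possibly at $\varphi_{j_*}$.
\end{lem}

\begin{proof}
Let $\mathbf B=(\partial\varphi_j/\partial g_i)$ and $\mathbf L=(\partial\varphi_j/\partial\sigma_l)$, with $j$ and $l$ active. Since $u_l(g_i)=0$, each entry of $\mathbf L$ is $u_l(\varphi_j)=s$ modulo $(2,\delta)$. The number of active indices is even, so $\mathbf L^2\equiv0$ modulo $(2,\delta)$. This gives existence and uniqueness, together with
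\[c(h)\equiv\sum_i\frac{\partial h}{\partial g_i}v_i+\sum_{l\text{ active}}\frac{\partial h}{\partial\sigma_l}\Bigl(\sum_{a<2N+2}\mathbf L^a\mathbf Bv\Bigr)_l\pmod{2^N}.\]

Expand every derivative into monomials. If the support of a coefficient contains $J_0$, its monomial involves at least $K-2$ variables, so it is divisible by $2^{K-3}$ at $p$. Such terms do not occur if $x_K=0$ and $h\ne\varphi_{j_*}$. To the stated precision, we may therefore replace these coefficients by the corresponding ones for independent sets. Then every coefficient depends only on the order type of its indices.

Let $I_i$ be an interval that does not contain the index of $h$. Group the terms according to the subset of $I_i$ that they involve. The sum of one group depends only on the size of that subset, and this size is at most $(2N+3)(N+2)$. By \eqref{binom}, only the empty subset contributes. Its contribution is the value at $x_i=0$.
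\end{proof}

The same count gives $z(\chi\psi)\equiv z(\chi)\pmod{2^K}$, so $\chi\psi\in\mathcal Y$ at every quadratic point. From now on take $v=(\xi(g_i))\in X^d$, and put $n=K-3-\rho$.

\begin{lem}\label{persist}
At each quadratic point $\psi$ there is a cocycle $\xi_\psi\colon\cG\to X\otimes\psi$ congruent to $c_{\psi,v}$ modulo $2^n$. The local pairings defined by $B$ vanish on $\xi$ and $\xi_\psi$ at all places of $\Sigma$.
\end{lem}

\begin{proof}
A cocycle $c\colon\cG\to Y\otimes\psi$ has $c(\sigma_j)=0$ for inactive $j$. For active $j$, the relation $r'_j$ gives $c(\sigma_j)=2(1-\varphi_j)^{-1}c(\varphi_j)$, and this factor is $1$ modulo $2^N$. Eliminating the $c(\sigma_j)$ as above, we identify the cocycles with the kernel of a matrix $\mathbf A_Y(\psi)$, by Lemma \ref{complete}. By Lemma \ref{homog}, $\mathbf A_Y(\psi)\equiv\mathbf A_Y\pmod{2^{K-3}}$.

Thus $h_{f_i}(\chi\psi)\le h_{f_i}(\chi)$ for all $i$, and minimality forces equality. So $\mathbf A_X(\psi)$ and $\mathbf A_X$ have the same rank. The Smith normal form then gives a vector in $\ker\mathbf A_X(\psi)$ congruent to $v$ modulo $2^n$. This vector defines $\xi_\psi$.

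Away from $2$ the local classes are torsion, while $H^2(G_v,\cO(1))$ is torsion-free. At $2$, the first component of $\xi_\psi$ is close to the non-zero class of $\xi'$. For large $K$, the images of $H^1(\Q,V)$ and $H^1(\Q,V\otimes\psi)$ are therefore the same one of the two isotropic lines.
\end{proof}

For $j\in I_i$, let $w_j\in X$ be $c_{p,v}(\varphi_j)$ at the point where $x_i=-2$ and the other coordinates vanish.

\begin{lem}\label{four}
We have $w_j\in4X$.
\end{lem}

\begin{proof}
Keep $x_i$ as a variable, and set the other coordinates to zero. The cocycle with values $v$ on the $g$'s and $0$ on the $\sigma$'s has the form $\xi+x_ic'$ modulo $x_i^2$. Let $\eta=\sum_{l\in I_i}\eta_l$. Form the $\Gamma$-module $X/2\oplus\F_2e$, with $he=e+\xi(h)$. Then
\[h\longmapsto c'(h)+\eta(h)(\xi(h)+e)\]
is a cocycle. It agrees with $\sum_{l\in I_i}u_l\cdot e$ on the generators, so its value at $\varphi_j$ is $2^mse=0$. Hence $c'(\varphi_j)\in2X$. Also $\xi(\varphi_j)\equiv\xi(\sigma_0)=0$ modulo $2^N$. Therefore $\mathbf Bv\equiv0\pmod4$ at $x_i=-2$, and $(w_j)=(1-\mathbf L)^{-1}\mathbf Bv$.
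\end{proof}

\subsection{The Cassels--Tate pairing}
Put
\[R=\cO[x_1,\dots,x_{K-1}]\big/\bigl(x_1^2(x_1+2),\ x_2(x_2+2),\ \dots,\ x_{K-1}(x_{K-1}+2)\bigr).\]
Let $\iota$ be the involution of $R$ that inverts each $1+x_i$. Let $\fa_k\subset R$ be the ideal of elements whose values at all points are divisible by $2^k$. Interpolation gives $\fa_k\subset2^{k-K}R$. On $X_R=X\otimes R$ we form cup products with the equivariant pairing $B(a,b^\iota)\in R(1)$.

Define cocycles $c_0,c_1\colon\mathcal F\to X_R$, for the actions with $x_K=0$ and $x_K=-2$ respectively. Both take the values $v$ on the $g$'s, and the value $x_i^2w_j/4$ on $\sigma_j$ for $j\in I_i$, $i<K$. For $j\in I_K$ put $c_0(\sigma_j)=0$ and $c_1(\sigma_j)=w_j$. On the remaining $\sigma_j$ both are zero. These values are integral by Lemma \ref{four}.

By Lemmas \ref{homog} and \ref{complete}, $c_0$ descends to $\cG$ modulo $\fa_N$, and $c_1$ descends modulo $\fa_n$. Moreover, $c_1\bmod\fa_n$ lifts at each place $v$ to a local cocycle $y_v$ modulo $\fa_{2n}$:
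\begin{itemize}
\item at $\Sigma$ and at the primes of $I_1,\dots,I_{K-1}$, take the restriction of $c_0$, which at $\Sigma$ is $\xi$;
\item for $j\in I_K$, take the coboundary with $y(\sigma_j)=y(\varphi_j)=w_j$;
\item elsewhere, take any unramified lift.
\end{itemize}
The reciprocity law for $c_0\cup c_0$ gives $\sum_v\inv_v(y_v\cup y_v)=0$.

Lift $c_1\bmod\fa_n$ to a cochain $c$ on $G_\Q$, and work modulo $\fa_{2n}\supset\fa_n^2$. The $3$-cocycle $dc\cup c$ is locally trivial, so it equals $d\theta$ for some $\theta$. Set
\[\mathcal Z=\sum_v\inv_v\bigl((c-y_v)\cup y_v-\theta\bigr)\in R/\fa_{2n}.\]
This is the Cassels--Tate pairing of $c_1$ with itself, in the sense of Morgan--Smith \cite{MS}. It does not depend on $c$ or $\theta$. We compute it in two ways.

\begin{lem}\label{Zzero}
We have $\mathcal Z\in4R$.
\end{lem}

\begin{proof}
At a quadratic point take $c=\xi_\psi$ and $\theta=0$. The terms at $\Sigma$ vanish by Lemma \ref{persist}. At active primes $y_v$ is a coboundary, and at the remaining primes everything is unramified. So $\mathcal Z$ vanishes at all quadratic points.

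Next, $\mathcal Z^\iota=\mathcal Z$. This is the duality identity of \cite{MS}, and the sign is as follows. Since $B$ is symmetric, exchanging the factors expresses $\mathcal Z^\iota$ as $\sum_v\inv_v(-y_v\cup(c-y_v)-\theta')$, where $d\theta'=c\cup dc$. Taking $\theta'=\theta-c\cup c$ gives
\[\mathcal Z^\iota=\mathcal Z+\sum_v\inv_v(y_v\cup y_v)=\mathcal Z.\]
As $\iota$ sends $\delta$ to $-\delta$, the coefficients of $\delta$ in the values of $\mathcal Z$ are killed by $2$. Hence $\mathcal Z\in\fa_{2n-1}\subset2^{2n-1-K}R\subset4R$.
\end{proof}

\begin{lem}\label{Znonzero}
We have $\mathcal Z\equiv2B(\xi(g),\xi(g'))\,x_1^2x_2\cdots x_{K-1}\pmod{4R}$.
\end{lem}

\begin{proof}
In $R/2$ we have $x_1^3=0$ and $x_1^\iota=x_1+x_1^2$, while $x_i^2=0$ and $x_i^\iota=x_i$ for $i>1$.

The class of $c_0\cup c_0$ modulo $2$ is locally trivial. At $\Sigma$ this follows from Lemma \ref{persist}. At a prime of $I_i$ with $i<K$, it follows from $c_0(\sigma_j)\in x_i^2X_R$ and $c_0(\varphi_j)\in(2,x_i)X_R$. So $c_0\cup c_0=d\Phi$ modulo $2$, with $\Phi$ unramified outside $\Sigma$ and the primes of $I_1,\dots,I_{K-1}$. The field $H$ cut out by $X_R/2$, $c_0$ and $\Phi$ has degree bounded independently of $\mathcal H$. We may thus assume that $H\subset E_{j-1}$ for $j\in I_K$.

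For $j\in I_K$, the $\tau_j$ restrict to a single element $\tau$ on $H$. An edge other than $J_0$ with largest vertex $j$ has a vertex outside our induced copy, so its commutator is trivial on $H$. Hence, on $H$,
\[\varphi_j=\tau\quad(j\in I_K,\ j\ne j_*),\qquad\varphi_{j_*}=\tau\gamma_{J_0}.\]
The elements $a=a_{J_0}$ and $b=b_{J_0}$ act trivially on $X_R$, so $c_0(\gamma_{J_0})=0$. With Lemma \ref{homog}, this shows that $c_0\bmod2$ vanishes on all the decomposition groups of $I_K$.

Let $\eta\colon G_\Q\to\F_2$ be the character of $I_K$. On $\mathcal F$ we have $c_1\equiv c_0\pmod2$. So we may take $c=c_0+2u$, with $u$ unramified outside $\Sigma$ and the primes of the copy. Then $dc\equiv2(du+\eta\cup c_0)\pmod4$, and modulo $4$ we may take $\theta=2(u\cup c_0+\eta\cup\Phi)$. At $\Sigma$ and at the primes of $I_1,\dots,I_{K-1}$ the local terms vanish, since $y_v=c_0$ and $\eta=0$ there. What remains is
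\[\mathcal Z\equiv2\sum_{j\in I_K}\Phi(\varphi_j)\equiv2\bigl(2^m\Phi(\tau)+\Phi(\gamma_{J_0})\bigr)\equiv2\Phi([a,b])\pmod4 .\]

If $\sigma$ acts by a scalar, then $c_0([\sigma,h])=(\sigma-1)c_0(h)+(1-h)c_0(\sigma)$. Modulo $2$ this gives
\[c_0(a)=x_1x_3\cdots x_{K-1}\,c_0(g),\qquad c_0(b)=x_2\,c_0(g').\]
Put $\beta=B(c_0(g),c_0(g')^\iota)$. By \eqref{comm},
\[\Phi([a,b])=x_2\cdots x_{K-1}\bigl(x_1\beta+(x_1\beta)^\iota\bigr)=\beta(0)\,x_1^2x_2\cdots x_{K-1}.\qedhere\]
\end{proof}

By \eqref{unit}, Lemmas \ref{Zzero} and \ref{Znonzero} contradict each other. This proves Theorem \ref{selmer}.

\section{Central $L$-values and subgroups of finite index}

The notation of this section is independent of the previous one. Let $f$ have weight $2k_f$, level $N_f$ and normalised Hecke eigenvalues $\lambda(n)$. A \emph{sequence} is a function of modulus at most $1$ supported on odd squarefree positive integers. The mark $\flat$ restricts a sum to squarefree integers. Put $\gamma=1/100$. Implied constants may depend on $f$ and $\epsilon$.

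\subsection{A weighted large sieve}

\begin{lem}\label{easy}
Let $\alpha,\beta$ be sequences supported in $[1,Z]$, and let $a$ be squarefree. Then
\[\sumf_{|k|\le K}\Bigl|\sum_{a\mid mm'}\alpha_m\beta_{m'}\js k{mm'}\Bigr|\ll a^{-3/5}(Z^2+K^2Z^{5/3}).\]
The same holds with the extra condition $(m,m')=1$.
\end{lem}

\begin{proof}
By duality and periodicity, $\sum^\flat_{|k|\le K}|\sum_m\alpha_m\js km|^2\ll Z(Z+K^3)$. The sum is also $\ll KZ^2$, hence $\ll Z^2(1+K^2Z^{-1/3})$. By Cauchy's inequality, the bilinear sum restricted to $a_1\mid m$ and $a_2\mid m'$ contributes $\ll(a_1a_2)^{-2/3}(Z^2+K^2Z^{5/3})$. Sum over the values of $(a,m)$, and detect coprimality by M\"obius inversion.
\end{proof}

\begin{lem}\label{majorant}
There are $\delta,C>0$ such that, for large $M$, there is a function $\nu(n)=\sum_{r\mid n}\nu_r\ge0$ with the following properties.
\begin{enumerate}
\item The $\nu_r$ are supported on squarefree $r\le M^\gamma$, and $\nu_r\ll C^{\omega(r)}$.
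\item For squarefree $n\le M^3$ we have $|\lambda(n)|\le\nu(n)$.
\item The mean of $\nu$ on the multiples of a squarefree $b$ is $\ll C^{\omega(b)}(\log M)^{-\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z=M^{1/(\log\log M)^2}$ and $J=C_1\log\log M$. Write
\[G(n)=\prod_{p\mid n,\ p\le z}|\lambda(p)|^{1/2}=\sum_{r\mid n}g_r,\qquad|g_r|\le1,\]
and let $G_J$ be the part with $\omega(r)<J$. Then $|G-G_J|\le2^{-J}3^{\omega_{\le z}(n)}$. So for squarefree $n$,
\[|\lambda(n)|\le2G_J(n)^2\,2^{\omega_{>z}(n)}+2\cdot4^{-J}9^{\omega(n)}.\]
Apart from $O(1)$ primes, a squarefree $n\le M^3$ is a product of $O(1)$ divisors of size at most $M^{\gamma/2}$. This gives Landreau's inequality $9^{\omega(n)}\ll\sum^\flat_{r\mid n,\,r\le M^{\gamma/2}}C^{\omega(r)}$. Apply it to $n$, and to the part of $n$ made of primes $>z$. Take the resulting upper bound as $\nu$. Then (1) and (2) hold.

With $C$ independent of $C_1$, we have
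\[\nu(n)\ll G(n)^2C^{\#\{p\mid n\,:\,z<p\le M\}}+4^{-J}C^{\#\{p\mid n\,:\,p\le M\}}.\]
The means of these two functions are Euler products, and the second is negligible for large $C_1$. For the first, use
\[|\lambda|\le1+\half(\lambda^2-1)-\tfrac1{18}(\lambda^2-1)^2\qquad(|\lambda|\le2),\]
as in \cite{EMS}. Rankin--Selberg theory for $f$ and its symmetric square then gives $\sum_{p\le z}(|\lambda(p)|-1)/p\le-\frac1{18}\log\log z+O(1)$. So (3) holds for any $\delta<1/18$.
\end{proof}

\begin{prop}\label{sieve}
Let $\alpha$ be a sequence supported in $(M,2M]$, and put $P(n)=\sum_m\alpha_m\js nm$. For $M^{2-\gamma}\le N\le M^3$,
\[\sumf_{n\le N}|\lambda(n)||P(n)|^2\ll(NM+N^{3/4}M^{3/2})(\log M)^{-\delta}.\]
\end{prop}

\begin{proof}
We may assume that all $m$ lie in one class modulo $4$. Take an even Schwartz function $w\ge0$ with $w\ge1$ on $[-1,1]$ and with $\hat w$ supported in $[-1,1]$. Put $K=4M^{3\gamma}$. The terms $n\le K$ are negligible. So it suffices to bound the sum of $\nu(n)w(n/N)|P(n)|^2$ over the integers $n=kt^2\neq0$ with $k$ squarefree and $|k|>K$. The diagonal $m=m'$ contributes $\ll NM(\log M)^{-\delta}$.

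For $m\ne m'$, put $e=(m,m')$ and $q=mm'/e^2$. Write $\nu(n)1_{(n,e)=1}=\sum_{r\mid n}\nu^e_r$, with $r\le eM^\gamma$ squarefree. By Poisson summation, the sum over \emph{all} $n$ is
\[\frac N{\sqrt q}\sum_r\frac{\nu_r^e}r\sum_{h\ne0}\js{rh}q\hat w\Bigl(\frac{hN}{rq}\Bigr).\]
Only $|rh|\le K$ occurs. Let $k$ be the squarefree part of $rh$. Put $r_1=(r,k)$ and $r=r_1g$, so that $h=gkt^2/r_1$. The sum becomes
\[\sumf_{|k|\le K}\js kq\sum_{r_1\mid k}\frac{N\,D}{r_1\sqrt q}\sum_{\substack{t\ge1\\(t,q)=1}}\hat w(yt^2),\qquad y=\frac{|k|N}{r_1^2q},\quad D=\sum_{(g,kq)=1}\frac{\nu^e_{r_1g}}g .\]
Put $W(s)=\int_0^\infty\hat w(t^2)t^{s-1}dt$. By Mellin inversion, the sum over $t$ equals
\begin{equation}\label{mellin}
\frac{\phi(q)}qW(1)y^{-1/2}+\frac1{2\pi i}\int_{(1/2)}W(s)\zeta(s)y^{-s/2}\sum_{a'\mid q}\frac{\mu(a')}{a'^s}\,ds .
\end{equation}

We must subtract the terms $n=kt^2$ with $|k|\le K$. Summing directly over $t$, they give
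\[\sumf_{|k|\le K}\js kq\sum_{r_1\mid k}D\,\frac{\phi(q)}q\sqrt{N/|k|}\int_0^\infty w(t^2)\,dt+O(KM^{\gamma+\epsilon}).\]
The integral equals $W(1)$, because $|x|^{-1/2}$ is its own Fourier transform. So these terms cancel the first term of \eqref{mellin} exactly. The errors add up to $O(M^{2+5\gamma})$.

It remains to bound the contribution of the integral in \eqref{mellin}. For squarefree $a$, the sum $\sum_{a\mid r}\nu^e_r/r$ is the mean of $\nu(n)1_{(n,e)=1}c_a(n)/\phi(a)$, where $c_a$ is Ramanujan's sum. Since $|c_a(n)|\le(a,n)$, it is $\ll a^{\epsilon-1}(\log M)^{-\delta}$ by Lemma \ref{majorant}(3). M\"obius inversion therefore gives $D=\sum_{a\mid q}D_a$, with $D_a$ independent of $q$ and
\[D_a\ll|k|^\epsilon a^{\epsilon-1}(\log M)^{-\delta}.\]
On $\Re s=\half$, the factor $Ny^{-s/2}/(r_1\sqrt q)$ is a function of $m$ times a function of $m'$, and is $\ll N^{3/4}(M/e)^{-1/2}|k|^{-1/4}$. Apply Lemma \ref{easy} to the coprime variables $m/e$ and $m'/e$. The total is
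\[\ll\frac{N^{3/4}}{(\log M)^{\delta}}\sum_{a,a'}\frac{a^{\epsilon-1}}{a'^{1/2}[a,a']^{3/5}}\sum_e\Bigl(\Bigl(\frac Me\Bigr)^{3/2}+K^2\Bigl(\frac Me\Bigr)^{7/6}\Bigr)\ll\frac{N^{3/4}M^{3/2}}{(\log M)^{\delta}}.\qedhere\]
\end{proof}

\subsection{Bilinear sums}
For odd $d$ put $A_d(Y)=\sum_n\lambda(n)\js ndn^{-1/2}\Omega(n/Y)$, where
\[\Omega(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k_f+s)}{\Gamma(k_f)}\Bigl(\frac{2\pi x}{\sqrt{N_f}}\Bigr)^{-s}\frac{ds}s .\]
We identify $\cX$ with a set of positive squarefree integers. If $\varepsilon(f)=+1$ and $d\in\cX$, the functional equation gives
\begin{equation}\label{afe}
L(f\otimes\chi_d,\half)=A_d(\theta d)+A_d(d/\theta)\qquad(\theta>0).
\end{equation}
For sequences supported in $(M,2M]$, put
\[\mathcal S(\alpha,\beta,\theta)=\sum_{m,m'}\alpha_m\beta_{m'}A_{mm'}(\theta mm').\]

The series $Z(s)=\sum_t\lambda(t^2)t^{-1-2s}=\prod_pZ_p(s)$ is $L(\mathrm{Sym}^2f,1+2s)/\zeta(2+4s)$ up to bad Euler factors. It is holomorphic and of polynomial growth for $\Re s\ge-\frac18$, and $Z(0)\ne0$. For squarefree $k$ prime to $d$, we have in this half-plane
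\begin{equation}\label{euler}
\sum_{(t,d)=1}\frac{\lambda(kt^2)}{t^{1+2s}}=Z(s)\lambda_k(s)\prod_{p\mid d}Z_p(s)^{-1}.
\end{equation}
Here $\lambda_k(s)\ll k^\epsilon$ is multiplicative, and $Z_p(s)^{-1}=1+O(p^{-3/4})$.

\begin{prop}\label{bilinear}
For $0<\theta\le1$ we have $\mathcal S(\alpha,\beta,\theta)\ll M^2$. If $\alpha$ is supported on integers with no prime factor $\le y$, then as $M\to\infty$,
\[\mathcal S(\alpha,\alpha,1)=Z(0)\sumf_{k\le M^\gamma}\frac{\lambda_k(0)}{\sqrt k}P(k)^2+O(M^2y^{-1/4})+o(M^2).\]
\end{prop}

\begin{proof}
Write $n=kt^2$ with $k$ squarefree. First let $k>M^\gamma$. The Hecke relations give $|\lambda(kt^2)|\le|\lambda(k)|\tau(t^2)$. Separate $m$ from $m'$ by Mellin inversion. Use the line $\Re s=-\frac18$ and the residue at $0$ if $n\le\theta M^2$, and a line far to the right otherwise. For fixed $t$ and $k\asymp N$, the contribution is
\[\ll_A\frac{\tau(t^2)}{t\sqrt N}\Bigl(1+\frac{Nt^2}{M^2}\Bigr)^{-A}\sup_\alpha\sumf_{k\le N}|\lambda(k)||P(k)|^2 .\]
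Heath-Brown's large sieve \cite[Thm.~1]{HB} bounds the supremum by $(MN)^\epsilon(M+N)M$. So the range $M^\gamma<N\le M^{2-\gamma}$ gives $O(M^{2-\gamma/3})$. By Proposition \ref{sieve}, the range $M^{2-\gamma}<N\le M^3$ gives $\ll M^2(\log M)^{-\delta}\sum_t\tau(t^2)t^{-3/2}$. Larger $N$ are negligible.

For $k\le M^\gamma$, evaluate the sum over $t$ by \eqref{euler}. Move the contour to $\Re s=-\frac18$ if $k\le\theta M^2$. Expand the product over $p\mid mm'$ as a sum over squarefree $a\mid mm'$, with coefficients $O(a^{\epsilon-3/4})$. Lemma \ref{easy} then gives the bound $O(M^2)$. When $\theta=1$, the shifted integral is $o(M^2)$. In the residue, the terms with $a>1$ have $a>y$ and contribute $O(M^2y^{-1/4})$.
\end{proof}

\subsection{Non-vanishing on cosets}

\begin{thm}\label{dense}
If $\varepsilon(f)=+1$, the set of $\chi\in\cX$ with $L(f\otimes\chi,\half)\neq0$ is dense.
\end{thm}

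\begin{proof}
Suppose that the central values vanish on a coset of a subgroup of index $I$. Twist $f$ by a representative and enlarge $S$. We may then assume that they vanish on a subgroup $H\subset\cX$ of index at most $I$. Enlarge $S$ again, so that $|\lambda_k(0)|k^{-1/2}\le1/(4I)$ for all squarefree $k>1$ prime to $S$.

Let $y$ be large. Let $\mathcal D$ be the set of $d\in\cX\cap(M,2M]$ with no prime factor $\le y$. For large $M$ we have $|\mathcal D|\gg_SM/\log y$. Some coset of $H$ meets $\mathcal D$ in a set $\mathcal A$ with $|\mathcal A|\ge|\mathcal D|/I$. Let $\alpha$ be the indicator function of $\mathcal A$. We bound $\mathcal S(\alpha,\alpha,1)$ from both sides.

\emph{Lower bound.} In Proposition \ref{bilinear}, $P(k)$ depends only on the part of $k$ prime to $S$. Summing over the other part turns $Z(0)$ into the non-zero constant
\[c_S=Z(0)\prod_{p\in S}L_p(f,\half)/Z_p(0).\]
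By Lemma \ref{easy}, the terms with $k>y$ contribute $O_S(M^2y^{-1/4})$. The characters $d\mapsto\js kd$, for squarefree $k\le y$ prime to $S$, are asymptotically orthogonal on $\mathcal D$. By Bessel's inequality, $\sum_kP(k)^2\le2I|\mathcal A|^2$ for large $M$. The term $k=1$ therefore dominates, and
\[|\mathcal S(\alpha,\alpha,1)|\gg_{S,I}M^2(\log y)^{-2}\]
once $y$, and then $M$, is large.

\emph{Upper bound.} Let $\alpha',\beta'$ be sequences supported on $\{m:e_0m\in\mathcal A\}$, for some $e_0$. Let $\mathcal C(\alpha',\beta',\theta)$ be the part of $\mathcal S(\alpha',\beta',\theta)$ with $(m,m')=1$. For these pairs $mm'\in H$, so \eqref{afe} gives
\begin{equation}\label{flip}
\mathcal C(\alpha',\beta',\theta)=-\mathcal C(\alpha',\beta',1/\theta).
\end{equation}
Sort all pairs by $e=(m,m')$, and write $\prod_{p\mid e}L_p(f,s)^{-1}=\sum_{r\mid e^2}c(r)r^{-s}$. This gives
\begin{equation}\label{gcd}
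\mathcal S(\alpha',\beta',\theta)=\mathcal C(\alpha',\beta',\theta)+\sum_{e>y}\sum_{r\mid e^2}\frac{c(r)}{\sqrt r}\,\mathcal C(\alpha'_{e,r},\beta'_{e,r},\theta e^2/r),
\end{equation}
where $\alpha'_{e,r}(m)=\alpha'_{em}\js rm$, and similarly for $\beta'$. We have
\[\sum_{e>y}e^{-2}\sum_{r\mid e^2}|c(r)|r^{-1/2}\le y^{-1/2}\]
for large $y$. Descending induction on $e_0$ now gives $\mathcal C(\alpha',\beta',\theta)\ll(M/e_0)^2$ for all $\theta$, uniformly in $y$. Indeed, \eqref{flip} reduces us to $\theta\le1$, where \eqref{gcd} and Proposition \ref{bilinear} apply.

Finally, $\mathcal C(\alpha,\alpha,1)=0$ by \eqref{flip}. So \eqref{gcd} gives $\mathcal S(\alpha,\alpha,1)\ll M^2y^{-1/2}$, which contradicts the lower bound.
\end{proof}

\section{Arithmetic applications}

\subsection{On simultaneous non-vanishing}

\begin{thm}\label{main}
Assume {\rm(Sign)}. For every finite set $S$ of places, there are infinitely many quadratic $\chi$, equal to $\chi_0$ at $S$, with $L(f_i\otimes\chi,\half)\ne0$ for all $i$.
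\end{thm}

\begin{proof}
Replace $f_i$ by $f_i\otimes\chi_0$, and enlarge $S$ so that Theorem \ref{zeta} applies to every $f_i$. By Theorems \ref{zeta} and \ref{dense}, each $z_{f_i}$ has dense support. By Lemma \ref{zerodiv}, so does $z=\prod_iz_{f_i}$. In particular, $z$ is non-zero at some non-trivial character.

Theorem \ref{selmer} gives $1\ne\chi\in\cX_S$ with $z_{f_i}(\chi)\ne0$ and $h_{f_i}(\chi)=1$ for all $i$. By Theorem \ref{zeta}, all the values $L(f_i\otimes\chi,\half)$ are non-zero. Adding the primes ramified in $\chi$ to $S$ and repeating gives infinitely many such characters.
\end{proof}

\subsection{On twists of rank zero}

\begin{cor}
Let $A/\Q$ be isogenous to a product of quotients of Jacobians $J_0(N)$. Suppose that its newforms satisfy {\rm(Sign)}, for instance because they share a root number. Then infinitely many quadratic twists of $A$ have finite Mordell--Weil group and finite Tate--Shafarevich group.
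\end{cor}

\begin{proof}
Apply Theorem \ref{main} to all these newforms, Galois conjugates included. Then apply the theorem of Kolyvagin--Logachev \cite{KL} to each simple factor of the twist.
\end{proof}

\subsection{On the Shimura maps}
Kohnen \cite{Ko} showed that some linear combination of the Shimura maps $\mathcal S_D\colon S^+_{k+1/2}(4)\to S_{2k}(\mathrm{SL}_2(\Z))$ is an isomorphism.

\begin{cor}
For each $k$, the map $\mathcal S_D$ is an isomorphism for infinitely many fundamental discriminants $D$ with $(-1)^kD>0$.
\end{cor}

\begin{proof}
If the eigenform $\sum c(n)q^n$ corresponds to $f$, then $\mathcal S_D$ sends it to $c(|D|)f$. By the Kohnen--Zagier formula \cite{KZ}, $c(|D|)\neq0$ exactly when $L(f\otimes\chi_D,\half)\ne0$. Apply Theorem \ref{main} to all eigenforms of weight $2k$, with $\chi_0(-1)=(-1)^k$.
\end{proof}

\begin{thebibliography}{NSW}
\bibitem[AP]{AP} U.~K.~Anandavardhanan and D.~Prasad, \emph{A local-global question in automorphic forms}, Compos. Math. 149 (2013).
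\bibitem[BT1]{BT0} A.~Burungale and Y.~Tian, \emph{A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin}, Ann. of Math. (2026).
\bibitem[BT2]{BT} A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field}, arXiv:2611.11566.
\bibitem[Di]{Di} A.~Diaconu, \emph{Goldfeld's conjecture implies simultaneous non-vanishing}, arXiv:2612.09182.
\bibitem[EMS]{EMS} P.~Elliott, C.~Moreno and F.~Shahidi, \emph{On the absolute value of Ramanujan's $\tau$-function}, Math. Ann. 266 (1984).
\bibitem[FW]{FW} B.~Ferrero and L.~Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979).
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).
\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).
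\bibitem[HK]{HK} J.~Hoffstein and A.~Kontorovich, \emph{The first non-vanishing quadratic twist of an automorphic $L$-series}, preprint (2010).
\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[Ko]{Ko} W.~Kohnen, \emph{Modular forms of half-integral weight on $\Gamma_0(4)$}, Math. Ann. 248 (1980).
\bibitem[KZ]{KZ} W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. 64 (1981).
\bibitem[KL]{KL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem[KPS]{KPS} P.~Koymans, C.~Pagano and M.~Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, arXiv:2609.11855.
\bibitem[KN]{KN} D.~Kriz and A.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint (2023).
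\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem[MS]{MS} A.~Morgan and A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, preprint (2021).
\bibitem[Mu]{Mu} R.~Munshi, \emph{A note on simultaneous nonvanishing twists}, J. Number Theory 132 (2012).
\bibitem[NR]{NR} J.~Ne\v set\v ril and V.~R\"odl, \emph{Ramsey classes of set systems}, J. Combin. Theory Ser. A 34 (1983).
\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[OA]{OA} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint (2026).
\bibitem[Sh]{Sh} J.~Shen, \emph{Chowla's nonvanishing conjecture over global function fields of odd characteristic}, arXiv:2612.34089.
\bibitem[Sm1]{Sm} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, J. Amer. Math. Soc. (2026).
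\bibitem[Sm2]{Sm2} A.~Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, preprint (2025).
\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).
\end{thebibliography}
\end{document}
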